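\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\mdim}{{\rm mdim}}
\newcommand{\Wdim}{{\rm Wdim}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}

\begin{document}

\title{Mean dimension and coprime torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37B02, 54F45; Secondary 55M35.}
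\keywords{mean dimension, embedding problem, marker property, uniform Rokhlin property, lamplighter group}

\begin{abstract}
We exhibit infinite amenable groups $\Gamma$ for which \emph{every} free action of mean dimension less than $d/2$ embeds in the shift $([0,1]^d)^\Gamma$. Neither minimality nor the marker property is assumed. We prove that all free actions of these groups have the uniform Rokhlin property and comparison. The groups include $\bQ/\bZ$, the Houghton groups, topological full groups of Cantor minimal systems, and $(\bZ/6)\wr\Lambda$ for every infinite amenable $\Lambda$.

For $\Gamma=\bZ$ the embedding statement is false, by a theorem of Dranishnikov and Levin. For the lamplighter group $(\bZ/q)\wr\bZ$, $q\geq 2$, we show that it holds exactly when $q$ is not a prime power.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By the Menger--N\"obeling theorem, a compact metrizable space of dimension less than $d/2$ embeds in $[0,1]^d$. The search for a dynamical counterpart has guided mean dimension theory since the work of Gromov \cite{G99} and Lindenstrauss--Weiss \cite{LW00}. It also lies behind the sofic and conditional versions of the invariant \cite{Li13,L22,L24}.

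A \emph{dynamical system} $\Gamma\curvearrowright X$ is a continuous action of a countable group on a nonempty compact metrizable space. The equivariant continuous maps from $X$ to the \emph{cubical shift} $([0,1]^d)^\Gamma$ are the maps $f^\Gamma(x)=(f(sx))_{s\in\Gamma}$ with $f\in C(X,[0,1]^d)$. Points with large stabilizers obstruct embeddings in a way that the mean dimension $\mdim(X)$ does not detect, so one naturally considers free actions.

\begin{problem}\label{main problem}
Let $\Gamma$ be an infinite amenable group. Does every free system $\Gamma\curvearrowright X$ with $\mdim(X)<d/2$ embed in $([0,1]^d)^\Gamma$?
\end{problem}

The known positive results all need a further hypothesis on the action. For minimal $\bZ$-actions, Lindenstrauss obtained an embedding when $\mdim(X)<d/36$ \cite{Lin99}. Gutman and Tsukamoto reached $d/2$ \cite{GT20}, which is optimal \cite{LT14}. Gutman, Qiao and Tsukamoto treated $\bZ^k$-actions with the marker property \cite{GQT19}. Naryshkin proved the embedding theorem for free actions having the uniform Rokhlin property and comparison (URPC), and derived URPC from the marker property when all conjugacy classes of $\Gamma$ are finite \cite{N24}. For general amenable groups, URPC is open even for free minimal actions; see \cite[Problem F]{N24} and \cite{GuL26}.

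Under freeness alone, the results so far have been negative. There are free $\bZ$-actions without the marker property \cite{TTY22}. Dranishnikov and Levin answered Problem \ref{main problem} in the negative for $\bZ$, and for every infinite group that is residually a finite $p$-group \cite{DL25}. Meyerovitch then introduced a larger invariant that detects their example \cite{M26}, and Shi proved an embedding theorem for $\bZ$-actions in terms of it \cite{S26}. To our knowledge, no infinite group was known for which Problem \ref{main problem} has a positive answer, or for which all free actions have the marker property.

The purpose of this paper is to provide a large class of such groups.

\begin{definition}\label{ECT}
A countable group $\Gamma$ has \emph{enough coprime torsion} if it has a locally finite subgroup $A$ with the following property. For every finite subgroup $E\leq A$, every finite set $W\subseteq\Gamma$ and every $N\in\bN$, the group
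$$A_W:=A\cap\bigcap_{w\in W}w^{-1}Aw$$
contains finite subgroups $P_1,P_2$ of coprime orders, both at least $N$, which commute elementwise with each other and with $E$.
\end{definition}

If $A$ is normal, then $A_W=A$. The class contains finitely generated metabelian groups and finitely generated simple amenable groups. Every countable amenable group is a subgroup of an amenable member of the class (Example \ref{examples}).

\begin{theorem}\label{main}
Let $\Gamma$ have enough coprime torsion. Then every free system $\Gamma\curvearrowright X$ has the marker property. If $\Gamma$ is amenable, then every free system $\Gamma\curvearrowright X$ has URPC.
\end{theorem}

Together with known consequences of URPC, this gives the principal theorems of mean dimension theory for all free actions of these groups.

\begin{corollary}\label{consequences}
Let $\Gamma$ be an amenable group with enough coprime torsion, and let $\Gamma\curvearrowright X$ be free.
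\begin{enumerate}
\item If $\mdim(X)<d/2$, then $f^\Gamma$ is an embedding for all $f$ in a dense $G_\delta$ subset of $C(X,[0,1]^d)$.
\item $\mdim(X)=0$ if and only if $X$ has the small boundary property.
\item Some compatible metric on $X$ has metric mean dimension $\mdim(X)$.
\item For every $\eta>0$ there is a factor map $\pi\colon X\to Y$ with $\mdim(Y)\leq\eta$ and $\mdim(\pi^{-1}(y))=0$ for all $y\in Y$.
\item If $X$ is minimal, then $C(X)\rtimes\Gamma$ has radius of comparison at most $\mdim(X)/2$, and it is $\mathcal Z$-stable when $\mdim(X)=0$.
\end{enumerate}
\end{corollary}

By (4), every such system of positive mean dimension has a factor map violating the dynamical Hurewicz inequality of \cite[Problem 1.1]{L24}. For $\bZ$, the first counterexample to that inequality is due to Tsukamoto \cite{T22}, and Shi found one over every system of positive mean dimension with the marker property \cite{S24}.

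The need for two primes is real, as the lamplighter groups show.

\begin{theorem}\label{dichotomy}
Let $H$ be a nontrivial finite abelian group and $\Gamma=H\wr\bZ^k$ with $k\geq1$. The following are equivalent:
\begin{enumerate}
\item $|H|$ is not a prime power;
\item every free $\Gamma$-system has the marker property;
\item for all $d$, every free $\Gamma$-system of mean dimension less than $d/2$ embeds in $([0,1]^d)^\Gamma$;
\item every free $\Gamma$-system of mean dimension zero embeds in some cubical shift;
\item every free $\Gamma$-system of mean dimension zero has the small boundary property.
\end{enumerate}
\end{theorem}

The examples in \cite{TTY22,DL25} rest on Borsuk--Ulam theorems for $p$-groups. Our starting point is the failure of such theorems for other finite groups. This phenomenon goes back to Conner and Floyd \cite{CF59}, and it underlies the counterexamples to the topological Tverberg conjecture \cite{O87,AKS23}. In Section \ref{finite section} we adapt their degree zero construction to cover any compact free $(P_1\times P_2)$-space by \emph{four} towers of height $|P_1|$ or $|P_2|$, whatever the dimension of the space.

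In Section \ref{tower section} we use the position of a point in these towers to round partitions of unity. This produces colorings of $X$ outside an arbitrarily sparse set, with a number of colors independent of the sparseness. The passage from colorings to F{\o}lner towers follows the strategy of \cite{N24}. Section \ref{application section} proves Corollary \ref{consequences}. Section \ref{prime section} treats the prime power case, and includes a short proof of the Dranishnikov--Levin theorem that does not use the Sullivan conjecture.

\section{Preliminaries}

We write $e_\Gamma$ for the identity of $\Gamma$, $\cF(\Gamma)$ for the family of its nonempty finite subsets, and $[m]=\{1,\dots,m\}$. Shift actions are given by $(s\omega)(t)=\omega(ts)$.

\subsection{Mean dimension}
A set $F\in\cF(\Gamma)$ is \emph{$(K,\delta)$-invariant} if $|KF\setminus F|<\delta|F|$. When $\Gamma$ is amenable, $\limsup_F$ is taken as $F$ becomes increasingly invariant.

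Let $\rho$ be a compatible metric on $X$ and put $\rho_F(x,x')=\max_{s\in F}\rho(sx,sx')$. For a closed set $C\subseteq X$, let $\Wdim_\varepsilon(C,\rho)$ be the least dimension of a compact metrizable space receiving a continuous map from $C$ whose fibers have $\rho$-diameter less than $\varepsilon$. Let $N_\varepsilon(X,\rho)$ be the largest size of an $\varepsilon$-separated set. The mean dimension and the metric mean dimension are
\begin{align*}
\mdim(C)&=\sup_{\varepsilon>0}\limsup_F\frac{\Wdim_\varepsilon(C,\rho_F)}{|F|},\\
\mdim_{\rm M}(X,\rho)&=\liminf_{\varepsilon\to0}\frac1{\log(1/\varepsilon)}\limsup_F\frac{\log N_\varepsilon(X,\rho_F)}{|F|}.
\end{align*}
One always has $\mdim(X)\leq\mdim_{\rm M}(X,\rho)$ \cite{LW00,Li13}. The system has the \emph{small boundary property} if $X$ has a basis of open sets whose boundaries are null for all invariant probability measures.

\subsection{Towers and comparison}
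An \emph{open castle} is a finite family $\{(S_i,V_i)\}$, with \emph{shapes} $S_i\in\cF(\Gamma)$ and open sets $V_i$, such that the \emph{levels} $sV_i$, $s\in S_i$, are all pairwise disjoint. Its \emph{remainder} is $X\setminus\bigcup_iS_iV_i$. A castle with one member is a \emph{tower}. The system has the \emph{marker property} if for every $S\in\cF(\Gamma)$ there is an open tower $(S,V)$ with $\Gamma V=X$.

For $C$ closed and $O$ open, write $C\prec O$ if there are finitely many open sets $U_j$ covering $C$ and elements $s_j\in\Gamma$ such that the sets $s_jU_j$ are pairwise disjoint subsets of $O$.

\begin{definition}\label{URPC}
A free action of an amenable group has \emph{URPC} if for all $K\in\cF(\Gamma)$ and $\delta>0$ there are an open castle $\{(S_i,V_i)\}$ with $(K,\delta)$-invariant shapes, and sets $S_i'\subseteq S_i$ with $|S_i'|\leq\delta|S_i|$, such that the remainder $R$ satisfies $R\prec\bigcup_iS_i'V_i$.
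\end{definition}

By \cite[Theorem 3.20]{N24}, this is the conjunction of Niu's uniform Rokhlin property \cite{Ni22} and comparison in the sense of \cite{K20}. Note that $\mu(R)\leq\delta$ for every invariant probability measure $\mu$.

If a finite group $E$ acts freely on a compact metrizable space, then the quotient map is a covering. Hence there are an $E$-invariant partition of unity $\varphi_1,\dots,\varphi_m$ and locally constant $E$-equivariant maps
\begin{equation}\label{trivialization}
\theta_j\colon\{\varphi_j>0\}\to E,\qquad j\in[m].
\end{equation}

The next lemma is a variant of \cite[Lemma 3.1]{N22}, proved by the same greedy argument.

\begin{lemma}\label{finite comparison}
Let a finite group $Q$ act freely on a compact metrizable space $X$. Let $C$ be closed and $O$ open, with $|C\cap Qx|\leq|O\cap Qx|$ for all $x\in X$. Then $C\prec O$.
\end{lemma}

\begin{proof}
Call a pair of sets \emph{admissible} if it satisfies this inequality on all orbits. By compactness there is an admissible pair $(C',O')$ of open sets with $C\subseteq C'$ and $\overline{O'}\subseteq O$. Given $q\in Q$, choose an open set $U$ with
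$$C\cap q^{-1}\overline{O'}\subseteq U\subseteq\overline U\subseteq C'\cap q^{-1}O,$$
and put $C_1=C\setminus U$ and $O_1=O'\setminus q\overline U$. Then $C_1\subseteq C'\setminus q^{-1}O'$ and $O_1\supseteq O'\setminus qC'$. The sets $C'\cap q^{-1}O'$ and $O'\cap qC'$ have equally many points in each orbit, so $(C_1,O_1)$ is admissible. Moreover $qC_1\cap O_1=\emptyset$.

Repeat this step with the new pair, running once through all $q\in Q$. The sets $qU$ obtained are pairwise disjoint subsets of $O$. The final pair $(C_*,O_*)$ is admissible and satisfies $QC_*\cap O_*=\emptyset$. Hence $C_*=\emptyset$, so the sets $U$ cover $C$.
\end{proof}

\subsection{Groups with enough coprime torsion}

\begin{example}\label{examples}
The following groups have enough coprime torsion.

(1) Any countable group with a normal abelian torsion subgroup $A$ whose primary components all have infinite index in $A$. An example is $\bQ/\bZ\times\Lambda$, for any countable group $\Lambda$.

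(2) The wreath product $H\wr\Lambda$, where $\Lambda$ is countably infinite and the order of the finite group $H$ is divisible by two distinct primes $p,q$. Take $A=\bigoplus_\Lambda H$, and place copies of $\bZ/p$ and $\bZ/q$ in disjoint sets of coordinates outside the support of $E$.

(3) Any countable group of permutations of $\bN$ containing the finitary alternating group $A$, such as a Houghton group. Here $A$ is normal, and each finite subgroup of $A$ commutes with arbitrarily large finite alternating subgroups.

(4) The topological full group $[[T]]$ of a minimal homeomorphism $T$ of the Cantor set, and its commutator subgroup. These groups are amenable \cite{JM13}. The commutator subgroup is simple, and it is finitely generated when $T$ is a subshift \cite{Ma06}.

To verify (4), let $\Gamma$ be either group. Let $A$ be the stabilizer in $\Gamma$ of a forward orbit $\mathcal O=\{T^nx_0:n\geq0\}$. It is locally finite (see \cite{JM13}). The set $\Phi=\bigcup_{w\in W}(w^{-1}\mathcal O\,\triangle\,\mathcal O)$ is finite, and every element of $A$ fixing $\Phi$ pointwise lies in $A_W$.

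Choose a nonempty clopen set $U$, disjoint from $E\Phi$, such that each element of $E$ either fixes $U$ pointwise or moves it off itself. Given $k$, use a point outside the orbit of $x_0$ to find a nonempty clopen set $V$ and integers $0\leq n_1<\dots<n_k$ such that the sets $T^{n_i}V$ are disjoint subsets of $U$ and $x_0\notin T^nV$ for $0\leq n\leq n_k$. Permuting these $k$ sets by powers of $T$ gives a copy of the alternating group on $k$ letters in $A$. Now replace each of its elements $\sigma$ by $\prod_a a\sigma a^{-1}$, with one $a\in E$ for each translate $aU$. The resulting copy lies in $A_W$ and commutes with $E$. For large $k$ it contains the required $P_1,P_2$.
\end{example}

Glasner and Liu recently proved the next lemma for all infinite amenable groups \cite{GlL26}. For our groups there is a short argument, modeled on \cite{N24e}.

\begin{lemma}\label{zero dimensional}
Let $\Gamma$ be an amenable group with enough coprime torsion, acting freely on a zero-dimensional compact metrizable space $\Omega$. For all $K\in\cF(\Gamma)$ and $\delta>0$, there is a clopen castle in $\Omega$ with $(K,\delta)$-invariant shapes and empty remainder.
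\end{lemma}

\begin{proof}
By \cite[Theorem 6.1]{KS20} and \cite[Proposition 3.6, Theorem 10.2]{K20}, such castles exist provided that $R\prec O$ whenever $R,O$ are clopen and $\mu(R)<\mu(O)$ for all invariant probability measures $\mu$.

Given such $R$ and $O$, averaging over a F{\o}lner set gives $L\in\cF(\Gamma)$ with $\sum_{l\in L}(1_{lO}-1_{lR})\geq1$ everywhere. Choose a finite subgroup $P\leq A_L$ with $|P|\geq2|L|^2$. The groups $lPl^{-1}$, $l\in L$, generate a finite subgroup $E\leq A$.

Using a clopen fundamental domain for $P$, choose clopen partitions $R=\bigsqcup_{l\in L}R_l$ and $O=\bigsqcup_{l\in L}O_l$ such that, in each $P$-orbit, the size of every piece is within $1$ of the average for its partition. For $\omega\in\Omega$, the set $l^{-1}E\omega$ is a union of $|E|/|P|$ orbits of $P$. Therefore
$$\sum_{l\in L}\bigl(|lO_l\cap E\omega|-|lR_l\cap E\omega|\bigr)\geq\frac{|E|}{|L|}-\frac{2|L||E|}{|P|}\geq0.$$
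So the formal disjoint union of the sets $lR_l\cap E\omega$ injects into that of the sets $lO_l\cap E\omega$. Choose these injections to be locally constant as $\omega$ ranges over a clopen fundamental domain for $E$. This gives an injection $R\to O$ that is locally given by elements of $L^{-1}EL$. Thus $R\prec O$.
\end{proof}

\section{Free actions of two finite groups of coprime orders}\label{finite section}

This section contains the topological input. Joins carry the diagonal action, and $P_1\times P_2$ acts on $P_i$ by left translation through the $i$th coordinate.

\begin{proposition}\label{four towers}
Let $P_1,P_2$ be nontrivial finite groups of coprime orders and $Q=P_1\times P_2$. Every compact metrizable space with a free $Q$-action admits a continuous equivariant map to
$$J=P_1*P_1*P_2*P_2.$$
\end{proposition}

Following the idea of Conner and Floyd \cite{CF59}, we construct a null-homotopic equivariant self-map of $J$. Say that a self-map of an $n$-dimensional complex $L$ has \emph{degree $k$} if it acts on $H_n(L;\bZ)$ as multiplication by $k$.

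\begin{lemma}\label{degree}
Let $n\geq1$, and let a finite group $H$ act simplicially on a finite, $n$-dimensional, $(n-1)$-connected complex $L$, freely on the set of $n$-simplices. If $L$ has an equivariant self-map of degree $k$, then it has one of degree $k+a|H|$ for every $a\in\bZ$.
\end{lemma}

\begin{proof}
The group $H_n(L)$ is the kernel of the boundary map $C_n(L)\to C_{n-1}(L)$, so it is a direct summand of the abelian group $C_n(L)$. Let $r\colon C_n(L)\to H_n(L)$ be a retraction. Then $r'=a\sum_{h\in H}hrh^{-1}$ is equivariant, and it restricts to multiplication by $a|H|$ on $H_n(L)$.

Choose one oriented $n$-simplex $\sigma$ in each orbit. By the Hurewicz theorem, $r'(\sigma)$ is represented by a map $S^n\to L$ with any prescribed base point. Alter the given self-map in the interior of $\sigma$ by pinching off a sphere and mapping it by this representative. Extend the alteration equivariantly, which is possible because the $n$-simplices are permuted freely. The new map sends $z\in H_n(L)$ to $kz+r'(z)$.
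\end{proof}

\begin{proof}[Proof of Proposition \ref{four towers}]
Choose integers $k_1,k_2$ such that $k_i\equiv1$ modulo $|P_i|$, while $|P_2|$ divides $k_1$ and $|P_1|$ divides $k_2$. The graph $J_i=P_i*P_i$ is connected, and $P_i$ permutes its edges freely. Applying Lemma \ref{degree} to the identity gives a $P_i$-equivariant self-map $\psi_i$ of $J_i$ of degree $k_i$.

The complex $J=J_1*J_2$ is $3$-dimensional and $2$-connected, and $Q$ permutes its $3$-simplices freely. By the natural isomorphism $H_3(J)\cong H_1(J_1)\otimes H_1(J_2)$, the equivariant map $\psi_1*\psi_2$ has degree $k_1k_2$, a multiple of $|Q|$. Lemma \ref{degree} now gives an equivariant map $\psi\colon J\to J$ of degree zero. Since $J$ is homotopy equivalent to a wedge of $3$-spheres and $\pi_3(J)\cong H_3(J)$, the map $\psi$ is null-homotopic, though not equivariantly.

By \eqref{trivialization}, any compact metrizable free $Q$-space maps equivariantly to a finite join $L=Q*\dots*Q$. It remains to map $L$ to $J$. The simplices of $L$ are permuted freely, so there is an equivariant map on the $0$-skeleton. Suppose that $f$ is an equivariant map from the $n$-skeleton to $J$. Then $\psi\circ f$ is null-homotopic on the boundary of every $(n+1)$-simplex. Extend it over one such simplex in each orbit, and then equivariantly over the $(n+1)$-skeleton. After finitely many steps we obtain the required map.
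\end{proof}

\section{Colorings and Rokhlin towers}\label{tower section}

In this section we prove Theorem \ref{main}. We fix $A\leq\Gamma$ as in Definition \ref{ECT} and a free system $\Gamma\curvearrowright X$. Amenability is used only in the last step.

For a finite subgroup $Q\leq\Gamma$ and a set $C\subseteq X$, put
$$D_Q(C)=\max_{x\in X}\frac{|C\cap Qx|}{|Q|},\qquad D(C)=\inf\{D_Q(C):Q\leq A\text{ finite}\}.$$
We have $D_{Q'}\leq D_Q$ when $Q\leq Q'$. As $A$ is locally finite, it follows that $D$ is finitely subadditive. Call $C$ \emph{$(W,\varepsilon)$-thin} if $D(wC)\leq\varepsilon$ for all $w\in W$. Since $D_{wQw^{-1}}(wC)=D_Q(C)$,
\begin{equation}\label{thin}
Q\leq A_W\text{ and }D_Q(C)\leq\varepsilon\quad\Longrightarrow\quad C\text{ is $(W,\varepsilon)$-thin}.
\end{equation}

Our rounding procedure reads a partition of unity at the base of a tower and uses different thresholds at different levels.

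\begin{lemma}\label{rounding}
Let a finite group $P$ act on a topological space $G$, and let $\tau\colon G\to P$ be locally constant and equivariant. Let $\varphi_1,\dots,\varphi_m$ be a partition of unity on $G$. Then there are a closed set $T\subseteq G$, meeting each orbit in at most $m^2$ points, and a locally constant map $j\colon G\setminus T\to[m]$ such that
$$\varphi_{j(x)}(\tau(x)^{-1}x)>0\qquad\text{for all }x\in G\setminus T.$$
\end{lemma}

\begin{proof}
Fix an injection $\lambda\colon P\to(0,\infty)$ and consider the continuous functions
$$x\mapsto\lambda(\tau(x))^i\,\varphi_i(\tau(x)^{-1}x),\qquad i\in[m].$$
Their maximum is positive. Let $T$ be the set where it is attained more than once, and let $j(x)$ be the maximizing index elsewhere. The point $\tau(x)^{-1}x$ is constant along each orbit. So on a given orbit, a tie for the maximum between two given indices determines $\lambda(\tau(x))$, and hence determines $x$.
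\end{proof}

We first construct towers for the finite subgroups of $A$.

\begin{lemma}\label{subgroup towers}
Let $E\leq A$ be finite, $W\in\cF(\Gamma)$ and $\varepsilon>0$. There are a closed, $E$-invariant, $(W,\varepsilon)$-thin set $B$ and a locally constant $E$-equivariant map $\theta\colon X\setminus B\to E$.
\end{lemma}

\begin{proof}
Take $\varphi_j,\theta_j$, $j\in[m]$, as in \eqref{trivialization}, and regard the $\varphi_j$ as functions on $\bar X=X/E$. Choose an integer $N\geq2$ with $(6+4m^2)/N\leq\varepsilon$.

Let $\tilde P_1,\tilde P_2\leq A_W$ be as in Definition \ref{ECT}, of orders at least $N|E|$, and put $\tilde Q=\tilde P_1\tilde P_2$. The subgroup $\tilde Q\cap E$ is central in $\tilde Q$, and by coprimality it equals $(\tilde P_1\cap E)(\tilde P_2\cap E)$. Set $P_i=\tilde P_i/(\tilde P_i\cap E)$. Then $|P_i|\geq N$, and $Q=P_1\times P_2$ acts freely on $\bar X$.

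Write $(H_1,H_2,H_3,H_4)=(P_1,P_1,P_2,P_2)$ and apply Proposition \ref{four towers} to $\bar X$. The join coordinates give a $Q$-invariant partition of unity $t_1,\dots,t_4$ on $\bar X$ and locally constant $Q$-equivariant maps
$$\tau_i\colon G_i:=\{t_i>0\}\to H_i.$$
Choose pairwise distinct prime numbers $\lambda(i,h)$, for $i\in[4]$ and $h\in H_i$. Consider the four continuous functions $t_i(y)\lambda(i,\tau_i(y))$, each extended by zero outside $G_i$. Let $G_i'\subseteq G_i$ be the open set where the $i$th function is strictly largest, and let $T_0=\bar X\setminus\bigcup_iG_i'$.

On a fixed $Q$-orbit the $t_i$ are constant. A tie for the maximum between $i$ and $i'$ therefore determines the ratio $\lambda(i,\tau_i(y))/\lambda(i',\tau_{i'}(y))$, and hence determines $\tau_i(y)$. This happens on a proportion at most $1/N$ of the orbit. Thus $T_0$ occupies a proportion at most $6/N$ of every $Q$-orbit.

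Apply Lemma \ref{rounding} to $H_i\curvearrowright G_i$, with $\tau_i$ and the $\varphi_j$. We obtain sets $T_i\subseteq G_i$ and maps $j_i$. The sets $G_i'\setminus T_i$ are open and pairwise disjoint. Let $B\subseteq X$ be the preimage of the complement of their union. This complement lies in $T_0\cup\dots\cup T_4$, so
$$D_{\tilde Q}(B)\leq(6+4m^2)/N\leq\varepsilon.$$
By \eqref{thin}, $B$ is $(W,\varepsilon)$-thin.

Fix a set-theoretic section $\ell\colon Q\to\tilde Q$. For $x\in X$ with image $y\in G_i'\setminus T_i$, define
$$\theta(x)=\theta_{j_i(y)}\bigl(\ell(\tau_i(y))^{-1}x\bigr).$$
This makes sense because $\varphi_{j_i(y)}(\tau_i(y)^{-1}y)>0$. The map $\theta$ is locally constant, and it is $E$-equivariant because $E$ commutes with $\tilde Q$.
\end{proof}

Next we treat an arbitrary element of $\Gamma$. It is essential that the number of colors below depends on neither $W$ nor $\varepsilon$.

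\begin{lemma}\label{coloring}
For every $g\in\Gamma\setminus\{e_\Gamma\}$ there is $M_g\geq3$ with the following property. For all $W\in\cF(\Gamma)$ and $\varepsilon>0$, there are a closed $(W,\varepsilon)$-thin set $B$ and a locally constant map $c\colon X\setminus B\to[M_g]$ such that $c(gx)\neq c(x)$ whenever $x,gx\notin B$.
\end{lemma}

\begin{proof}
Since $g$ has no fixed point, there is a partition of unity $\varphi_1,\dots,\varphi_m$ with $\varphi_j(x)\varphi_j(gx)=0$ for all $j$ and $x$. We show that $M_g=3m$ works.

Choose $N\geq2m^2/\varepsilon$ and a finite subgroup $P\leq A_{W\cup\{g\}}$ with $|P|\geq N^2$. Let $Z$ be the centralizer of $g$ in $P$, and let $E\leq A$ be the finite group generated by $P$ and $gPg^{-1}$. Put $n=|E|$ and $I=\{g^k:|k|\leq n\}$. Lemma \ref{subgroup towers} gives a closed, $E$-invariant, $(WI,\varepsilon/(2|I|))$-thin set $B_0$ and a locally constant equivariant map $\theta\colon X\setminus B_0\to E$. The closed set $B_1=IB_0$ is $(W,\varepsilon/2)$-thin.

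Number the elements of $E$ from $1$ to $n$, and for $x\notin B_0$ let $r(x)$ be the number of $\theta(x)$. Consider the points $x\notin B_0$ with $g^kx\notin B_0$ for all $|k|\leq r(x)$. For these, define $c_1(x)\in[3]$ by induction on $r(x)$, as the least color not taken by those of $gx,g^{-1}x$ that have a smaller value of $r$. Such neighbors satisfy the same condition, so they have already been colored. The map $c_1$ is defined and locally constant on $X\setminus B_1$, and
\begin{equation}\label{first coloring}
x,gx\notin B_1\text{ and }\theta(gx)\neq\theta(x)\quad\Longrightarrow\quad c_1(gx)\neq c_1(x).
\end{equation}
It remains to deal with
$$\Delta=\{x\in X\setminus B_1:\theta(gx)=\theta(x)\},$$
which is closed in $X\setminus B_1$. Since $|P|\geq N^2$, one of the following cases occurs.

\medskip
{\bf Case 1.} $[P:Z]\geq N$.

Suppose that $x,px\in\Delta$ with $p\in P$. Then
$$p\theta(x)=\theta(px)=\theta(gpx)=gpg^{-1}\theta(gx)=gpg^{-1}\theta(x),$$
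so $p\in Z$. Hence $D_P(\Delta)\leq1/N\leq\varepsilon/2$. By \eqref{thin} and \eqref{first coloring}, we may take $B=B_1\cup\Delta$ and $c=c_1$.

\medskip
{\bf Case 2.} $|Z|\geq N$.

Choose a map $\zeta\colon E\to Z$ with $\zeta(za)=z\zeta(a)$ for all $z\in Z$ and $a\in E$. Apply Lemma \ref{rounding} to $Z\curvearrowright X\setminus B_0$, with $\tau=\zeta\circ\theta$ and the $\varphi_j$, obtaining $T$ and $j$. Then $D_Z(T)\leq m^2/N\leq\varepsilon/2$, so $B=B_1\cup T$ is closed and $(W,\varepsilon)$-thin. Let $c=(c_1,j)$, with values in $[3]\times[m]$.

Suppose that $x,gx\notin B$. If $x\notin\Delta$, then \eqref{first coloring} applies. If $x\in\Delta$, then $\tau(gx)=\tau(x)$, and this element commutes with $g$. For $b=\tau(x)^{-1}x$ we thus have $\varphi_{j(x)}(b)>0$ and $\varphi_{j(gx)}(gb)>0$. By the choice of the partition of unity, $j(gx)\neq j(x)$.
\end{proof}

The colorings let us transfer castles from a zero-dimensional system to $X$.

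\begin{proposition}\label{transfer}
There is a free zero-dimensional system $\Gamma\curvearrowright\Omega$ with the following property. Let $\{(S_i,U_i)\}$ be a clopen castle in $\Omega$, and let $L_i\in\cF(\Gamma)$ satisfy $\bigcup_iL_iU_i=\Omega$. Then for every $\varepsilon>0$ there is an open castle $\{(S_i,V_i)\}$ in $X$ with
$$D\Bigl(X\setminus\bigcup_iL_iV_i\Bigr)<\varepsilon.$$
\end{proposition}

\begin{proof}
For $g\neq e_\Gamma$, let $\Omega_g$ be the subshift of all $\omega\in[M_g]^\Gamma$ with $\omega(gs)\neq\omega(s)$ for every $s\in\Gamma$. Its points are the proper colorings of a graph of degree at most two. Since $M_g\geq3$, every proper partial coloring extends to a point of $\Omega_g$. Moreover $g$ has no fixed point in $\Omega_g$. Hence $\Omega=\prod_{g\neq e_\Gamma}\Omega_g$ is a free zero-dimensional system.

Choose finite sets $F\subseteq\Gamma\setminus\{e_\Gamma\}$ and $L\in\cF(\Gamma)$ such that membership of $\omega$ in each $U_i$ depends only on the values $\omega_g(s)$ with $g\in F$ and $s\in L$. Put $W=\bigcup_iL_iL^{-1}$. Lemma \ref{coloring} gives colorings $c_g$, $g\in F$, defined outside a common closed set $B$ with $D(WB)<\varepsilon$.

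Call $\omega\in\Omega$ a \emph{model} of $x\in X$ if $\omega_g(s)=c_g(sx)$ for all $g\in F$ and all $s\in\Gamma$ with $sx\notin B$. By the extension property, every point has a model. If $\omega$ is a model of $x$, then $s\omega$ is a model of $sx$. Let $V_i$ be the set of $x$ such that $Lx\cap B=\emptyset$ and some model of $x$, equivalently every model of $x$, lies in $U_i$. This set is open.

If $x\in sV_i$, then every model of $x$ lies in $sU_i$. Hence $\{(S_i,V_i)\}$ is a castle. Now let $x\notin WB$, and let $\omega$ be a model of $x$. Choose $i$ and $s\in L_i$ with $\omega\in sU_i$. Then $Ls^{-1}x\cap B=\emptyset$, so $x\in sV_i$. Thus $X\setminus\bigcup_iL_iV_i\subseteq WB$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Omega$ be as in Proposition \ref{transfer}, and let $S\in\cF(\Gamma)$. Cover $\Omega$ by finitely many bases of clopen towers of shape $S$. Starting from $U=\emptyset$, add to $U$ the part of each base in turn that lies outside $S^{-1}SU$. This gives a clopen tower $(S,U)$ with $S^{-1}SU=\Omega$. By Proposition \ref{transfer} there is an open tower $(S,V)$ in $X$ with $D(X\setminus S^{-1}SV)<1$. Then $S^{-1}SV$ meets every orbit, so $\Gamma V=X$. This proves the marker property.

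Now assume that $\Gamma$ is amenable, and fix $K\in\cF(\Gamma)$ and $0<\delta<1$. Choose a finite subgroup $E\leq A$ with $|E|\geq2/\delta$. Apply Lemma \ref{zero dimensional}, and then Proposition \ref{transfer} with $L_i=S_i$. We obtain an open castle $\{(S_i,V_i)\}$ in $X$ with $(K\cup E,\delta)$-invariant shapes, whose remainder $R$ satisfies $D(R)<1/(|E|+1)$.

Let $S_i'\subseteq S_i$ contain exactly one element from each coset $Es$ that meets $S_i$. Then
$$|S_i'|=|ES_i|/|E|\leq2|S_i|/|E|\leq\delta|S_i|.$$
The open set $O=\bigcup_iS_i'V_i$ satisfies $X\setminus R\subseteq EO$. Choose a finite group $Q$ with $E\leq Q\leq A$ and $D_Q(R)\leq1/(|E|+1)$. For every $x\in X$,
$$|O\cap Qx|\geq\frac{|Q|-|R\cap Qx|}{|E|}\geq\frac{|Q|}{|E|+1}\geq|R\cap Qx|.$$
Lemma \ref{finite comparison} gives $R\prec O$, as required.
\end{proof}

\section{Applications to mean dimension}\label{application section}

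We now deduce Corollary \ref{consequences}. We use the following known results, in which $\dim(X,\Gamma)$ denotes Meyerovitch's dynamical dimension. Its definition is not needed here.

\begin{theorem}\label{known}
Let $\Gamma$ be an infinite amenable group, and let $\Gamma\curvearrowright X$ be free with URPC.
\begin{enumerate}
\item[(a)] If $\mdim(X)<d/2$, then $X$ embeds in $([0,1]^d)^\Gamma$ \cite[Theorem A]{N24}, and the functions $f$ for which $f^\Gamma$ is an embedding form a dense $G_\delta$ set \cite{GuL26}.
\item[(b)] One has $\mdim(X)=\dim(X,\Gamma)$, and this number vanishes exactly when $X$ has the small boundary property \cite[Theorems 9.2 and 5.1]{M26}.
\item[(c)] By \cite[Theorem D]{GPW26}, there are a compatible metric $\rho$ and finite Borel partitions $\xi_\varepsilon$ of $\rho$-mesh less than $\varepsilon$ such that
$$\limsup_{\varepsilon\to0}\frac{\sup_\mu H_\mu(\xi_\varepsilon)}{\log(1/\varepsilon)}\leq\dim(X,\Gamma),$$
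where $\mu$ ranges over the invariant probability measures.
\item[(d)] If $X$ is minimal, then $C(X)\rtimes\Gamma$ has radius of comparison at most $\mdim(X)/2$, and it is $\mathcal Z$-stable when $\mdim(X)=0$. These results are due to Niu; see \cite{Ni22} and \cite[Section 1]{N24}.
\end{enumerate}
\end{theorem}

For part (4) we follow Tsukamoto \cite{T22} and Shi \cite{S24}, using an observation of Gromov. Let $\Delta^{m-1}\subseteq[0,1]^m$ be the standard simplex.

\begin{lemma}\label{Gromov}
For $N,m\in\bN$ and $\kappa>0$ there is a continuous map $G\colon[0,1]^N\to\Delta^{m-1}$ with $\Wdim_\kappa(G^{-1}(t),\|\cdot\|_\infty)\leq N/m$ for all $t$.
\end{lemma}

\begin{proof}
Take the barycentric subdivision of a triangulation of mesh less than $\kappa/2$. Color the barycenter of each $k$-simplex by $k$ modulo $m$, and let $G$ sum the barycentric coordinates of each color. On a given fiber some color has positive weight. Project the fiber to the subcomplex spanned by the vertices of that color, which has dimension at most $N/m$. This moves each point by less than $\kappa/2$.
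\end{proof}

\begin{proof}[Proof of Corollary \ref{consequences}]
By Theorem \ref{main}, $X$ has URPC. Parts (1), (2) and (5) follow from Theorem \ref{known}.

For (3), take $\rho$ and $\xi_\varepsilon$ from Theorem \ref{known}(c). Let $\mathcal U$ be the cover by open $2\varepsilon$-balls around the points of a finite $\varepsilon$-dense set. Then $\xi_\varepsilon$ refines $\mathcal U$. The local variational principle \cite{HYZ11} gives $h_{\rm top}(\mathcal U)\leq\sup_\mu H_\mu(\xi)$ for every finite Borel partition $\xi$ refining $\mathcal U$. Hence
$$\limsup_F\frac{\log N_{5\varepsilon}(X,\rho_F)}{|F|}\leq h_{\rm top}(\mathcal U)\leq\sup_\mu H_\mu(\xi_\varepsilon).$$
It follows that $\mdim_{\rm M}(X,\rho)\leq\dim(X,\Gamma)=\mdim(X)$. The reverse inequality always holds.

For (4), fix a compatible metric $\rho$. It suffices to find, for each $\varepsilon>0$, a factor of mean dimension at most $\varepsilon$ whose fibers $C$ satisfy
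\begin{equation}\label{small fibers}
\limsup_F\frac{\Wdim_\varepsilon(C,\rho_F)}{|F|}\leq\varepsilon.
\end{equation}
Indeed, mean dimension is subadditive on countable products, so we may then take the joint factor for $\varepsilon=2^{-k}\eta$, $k\geq1$.

Choose a continuous map $u\colon X\to[0,1]^n$ and $\kappa>0$ such that $\|u(x)-u(x')\|_\infty<\kappa$ implies $\rho(x,x')<\varepsilon$. Let $m\geq2n/\varepsilon$. Since $\Gamma$ is infinite, URPC gives an open castle $\{(S_i,V_i)\}$ with all $|S_i|\geq m/\varepsilon$, whose remainder $R$ satisfies $\sup_\mu\mu(R)\leq\varepsilon/(2n)$. Put $S=\bigcup_iS_i$. Take $G_i$ from Lemma \ref{Gromov} with $N=n|S_i|$, and continuous functions $\chi_i\colon X\to[0,1]$ with $\{\chi_i>0\}=V_i$. Define $f=(f_i)_i$ by
$$f_i(x)=\chi_i(x)\,G_i\bigl((u(sx))_{s\in S_i}\bigr)\in[0,1]^m.$$

For $x\in X$, call $S_it$ a \emph{tile} of $x$ if $tx\in V_i$. The tiles of $x$ are pairwise disjoint. So $(f(tx))_{t\in F}$ has at most $m|SF|/\min_i|S_i|\leq\varepsilon|SF|$ nonzero coordinates, which gives $\mdim(f^\Gamma(X))\leq\varepsilon$.

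All points of a fiber $C$ of $f^\Gamma$ have the same tiles. For each tile $S_it$, the value $G_i((u(stx))_{s\in S_i})$ is constant on $C$, so $\Wdim_\varepsilon(C,\rho_{S_it})\leq n|S_i|/m$. The tiles meeting $F$ lie in $SS^{-1}F$. Therefore, for any $x\in C$,
$$\Wdim_\varepsilon(C,\rho_F)\leq\frac nm|SS^{-1}F|+n\,|\{t\in F:tx\in R\}|.$$
Since $R$ is closed, the upper frequency of visits to $R$ along F{\o}lner sets is at most $\sup_\mu\mu(R)$. This proves \eqref{small fibers}.
\end{proof}

\section{The prime power case}\label{prime section}

In this section we prove Theorem \ref{dichotomy}. Its negative half comes from the following result, which is essentially due to Dranishnikov and Levin \cite{DL25}. Their proof uses the equivariant Sullivan conjecture. We give a direct construction, in which each orbit of a finite $p$-group lies inside an orbit of an elementary abelian $p$-group.

\begin{theorem}\label{DL}
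Let $\Gamma$ be a countably infinite group that is residually a finite $p$-group. There is a free equicontinuous system $\Gamma\curvearrowright X$ such that:
\begin{enumerate}
\item[(i)] every continuous function $X\to\bR$ is constant on some orbit;
\item[(ii)] for every $d$ and every continuous $f\colon X\to\bR^d$, some point of $f^\Gamma(X)$ has a finite orbit.
\end{enumerate}
\end{theorem}

Let $C_p\subseteq\bC$ be the group of $p$th roots of unity. It acts on the unit sphere $S(\bC^n)$ by scalar multiplication. We need a standard Borsuk--Ulam lemma.

\begin{lemma}\label{BU}
If $n_i\geq rp^i$ for all $i\in[m]$, then every continuous map $f\colon\prod_{i=1}^mS(\bC^{n_i})\to\bR^r$ is constant on some orbit of $C_p^m$.
\end{lemma}

\begin{proof}
The quotient is a product of lens spaces. Its mod $p$ cohomology contains $\bF_p[x_1,\dots,x_m]/(x_1^{n_1},\dots,x_m^{n_m})$, where $x_i$ is the first Chern class of the line bundle associated with the $i$th coordinate character.

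Suppose that $f$ is constant on no orbit. Then $u\mapsto(f(au))_{a\in C_p^m}$, taken modulo constants, is a nowhere vanishing section of the bundle associated with $r$ copies of each nontrivial character. The top Chern class of this bundle is
$$\prod_{a\in\bF_p^m\setminus\{0\}}(a_1x_1+\dots+a_mx_m)^r.$$
In the lexicographic order with $x_m>\dots>x_1$, its leading monomial is $\prod_ix_i^{r(p^i-p^{i-1})}$. The exponent of each $x_i$ is less than $n_i$, so the class is nonzero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{DL}]
Choose normal subgroups $\Gamma=\Gamma_0>\Gamma_1>\cdots$ with trivial intersection and $[\Gamma_k:\Gamma_{k+1}]=p$. Put $Q_k=\Gamma/\Gamma_k$. The kernel of $Q_{k+1}\to Q_k$ is central, and we identify it with $C_p$. Let $n_i=p^{2i}$.

We construct integers $0=m_0<m_1<\cdots$ and compact $C_p^{m_k}$-invariant sets $X_k\subseteq\prod_{i\leq m_k}\bC^{n_i}$. Each $X_k$ will carry a free action of $Q_k$ whose orbits are contained in orbits of $C_p^{m_k}$. Let $X_0$ be a point.

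Suppose that $X_k$ is given. Each $C_p^{m_k}$-orbit is a finite free $Q_k$-set. It therefore has a $C_p^{m_k}$-invariant open neighborhood admitting a locally constant $Q_k$-equivariant map to $Q_k$. Cover $X_k$ by finitely many such sets $O_i$, indexed by $m_k<i\leq m_{k+1}$, and lift these maps to locally constant maps $t_i\colon O_i\to Q_{k+1}$. Choose a $C_p^{m_k}$-invariant partition of unity $(\lambda_i)$ with supports in the sets $O_i$. Put
$$X_{k+1}=\bigl\{(x,(v_i)_{m_k<i\leq m_{k+1}}):x\in X_k,\ v_i\in\bC^{n_i},\ \|v_i\|=\lambda_i(x)\bigr\}.$$
For $q\in Q_{k+1}$, let $c_i(q,x)=t_i(qx)^{-1}q\,t_i(x)\in C_p$ if $x\in O_i$, and $c_i(q,x)=1$ otherwise. Each $c_i$ is a cocycle, and $v_i=0$ outside the support of $\lambda_i$. So
$$q(x,(v_i))=(qx,(c_i(q,x)v_i))$$
defines a continuous action, whose orbits are contained in orbits of $C_p^{m_{k+1}}$. The central subgroup $C_p$ acts by scalars on the nonzero vector $(v_i)$, so the action is free. This completes the induction.

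The inverse limit $X$ of the $X_k$ is a free equicontinuous $\Gamma$-system. Given $f\colon X\to\bR^d$, choose $k$ with $p^k\geq d$ and a set $L$ of coset representatives for $\Gamma_k$. Define $\tilde f(x)=(f(sx))_{s\in L}\in\bR^r$, where $r=dp^k\leq p^{2k}$.

Fix $y\in X_k$. The recursion $v_i=\lambda_i(x)u_i$ defines a continuous map from $\prod_{i>m_k}S(\bC^{n_i})$ to the fiber of $X$ over $y$, equivariant for the group $\mathbf C=\prod_{i>m_k}C_p$. Since $m_k\geq k$, we have $n_{m_k+i}\geq rp^i$. By Lemma \ref{BU}, for each $m$ the fiber contains a point at which $\tilde f$ is constant along the orbit of the first $m$ factors of $\mathbf C$. By compactness and continuity, $\tilde f$ is constant on $\mathbf Cx$ for some $x$ in the fiber.

By construction $\Gamma_kx\subseteq\mathbf Cx$. Hence $f(stx)=f(sx)$ for all $s\in L$ and $t\in\Gamma_k$, so $\Gamma_k$ fixes $f^\Gamma(x)$. This proves (ii). When $d=1$ we may take $k=0$, which proves (i).
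\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
If (1) holds, then (2)--(5) follow from Example \ref{examples}(2), Theorem \ref{main} and Corollary \ref{consequences}.

Suppose that $H$ is a $p$-group. The finite $p$-quotients $H\wr(\bZ/p^n)^k$ separate the elements of $\Gamma$, so Theorem \ref{DL} provides a free system $X$. It has mean dimension zero, being equicontinuous. By (ii) it embeds in no cubical shift, so (3) and (4) fail.

If $(S,V)$ were an open tower with $|S|\geq2$ and $\Gamma V=X$, then the distance to $X\setminus V$ would be nonconstant on every orbit, contrary to (i). So (2) fails. Finally, a free system with the small boundary property has open castles with arbitrarily invariant shapes and uniformly small remainders \cite{KS20}, and hence has the marker property \cite[Section 3]{N24}. So (5) fails as well.
\end{proof}

\section{Questions}

Our method depends on commuting torsion. It does not decide whether all free minimal actions of an arbitrary amenable group have URPC, and that problem remains open. There is also a gap between Theorems \ref{main} and \ref{DL}.

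\begin{question}
Does Problem \ref{main problem} have a positive answer for $H\wr\bZ$ when $H$ is a nonabelian finite $p$-group? Does it have a positive answer for some torsion-free amenable group?
\end{question}

\end{document}
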